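\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\SCD}{\textsf{SCD}}
\newcommand{\UMPS}{\textsf{UMPS}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Grow}{\Gamma^{\mathrm{row}}}
\newcommand{\Ghash}{\Gamma^{\mathrm{hash}}}
\newcommand{\Gsum}{\Gamma^{\mathrm{sum}}}
\newcommand{\tin}{^{\mathrm{in}}}
\newcommand{\tout}{^{\mathrm{out}}}
\newcommand{\Ball}{\operatorname{Ball}}

\title{Almost Polynomial Hardness of Scheduling\\ with Non-Uniform Communication Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
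\maketitle

\begin{abstract}
In Scheduling with Communication Delays (\SCD), we are given $N$ jobs with precedence constraints, and each constraint carries a delay that is incurred if its two jobs run on different machines. The goal is to minimize the makespan. Polylogarithmic approximations are known when all delays are equal, and it has been open whether they extend to arbitrary delays. The best previous negative result is a $(\log N)^{1-\epsilon}$-hardness of approximation, unless $\NP$ has quasi-polynomial time Las Vegas algorithms.

We prove that \SCD{} is $\NP$-hard to approximate within a factor $N^{\Omega(1/\log\log N)}$, and that it has no $N^{o(1)}$-approximation under the Exponential Time Hypothesis. This holds for unit-length jobs, an unlimited number of machines, and three distinct delay values. The proof is a recursive construction, and it does not use the PCP theorem. We also show that the previous approach, a reduction from Unique Machine Precedence Scheduling, cannot give such a bound. That problem, and more generally makespan minimization on unrelated machines with arbitrary precedence constraints, has a polylogarithmic approximation.
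\end{abstract}

\section{Introduction}

This paper studies Scheduling with Communication Delays (\SCD). The input is a directed acyclic graph on $N$ jobs, a length $p_j$ for each job $j$, and a delay $c_{jk}\ge0$ for each arc $(j,k)$. Every job runs exactly once, without interruption, on one of a number of identical machines. For an arc $(j,k)$, job $k$ may start as soon as $j$ completes if both run on the same machine. Otherwise it must wait $c_{jk}$ additional time units. The goal is to minimize the \emph{makespan}, the time at which the last job completes. The model goes back to Rayward-Smith~\cite{RS} and to Papadimitriou and Yannakakis~\cite{PY}. The approximability of scheduling with communication delays is on the list of ten open problems of Schuurman and Woeginger~\cite{SW}, and on its update by Bansal~\cite{Bansal}.

When all delays have the same value $c$, Davies, Kulkarni, Rothvoss, Tarnawski and Zhang~\cite{DKRTZ} gave an $O(\log c\cdot\log m)$-approximation on $m$ machines. Maiti et al.~\cite{MRSSV} independently obtained a polylogarithmic factor, and Rajaraman, Stalfa and Yang~\cite{RSY} handled certain structured non-uniform delays. Whether a polylogarithmic factor is achievable for arbitrary delays remained open. On the negative side, only small constant factors were known for a long time~\cite{HLV}. To our knowledge, the best current bound is due to Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski and Zhang~\cite{DKRSTZ}: there is no $(\log N)^{1-\epsilon}$-approximation, unless $\NP$ has quasi-polynomial time Las Vegas algorithms. Our main result answers the open question in the negative, with an almost polynomial factor, assuming only $\mathsf P\ne\NP$.

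The bound of~\cite{DKRSTZ} comes from a related problem, Unique Machine Precedence Scheduling (\UMPS). Here there are no delays, but each job has a prescribed machine. \UMPS{} reduces to \SCD, and it inherits the hardness of job shop scheduling proved by Mastrolilli and Svensson~\cite{MS}. For unit-length jobs, a $(\log N)^{\Omega(1)}$-hardness appears in~\cite{GRT}. Davies et al.~\cite{DKRSTZ} conjectured that \UMPS{} is hard to approximate within a polynomial factor, which would imply the same for \SCD. In turn, \UMPS{} is a special case of the classical problem $R|\mathrm{prec}|C_{\max}$, where job $j$ has length $p_{ij}$ on machine $i$. For the latter, Kumar et al.~\cite{KMPS} gave a polylogarithmic approximation when the precedence graph is a forest. We are not aware of such a result for general precedence graphs.

\paragraph{Our Results and Techniques.}
Our main results are the following two theorems.

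\begin{theorem}\label{thm:main}
There is a constant $\gamma>0$ such that, unless $\mathsf P=\NP$, no polynomial-time algorithm approximates \SCD{} within a factor $N^{\gamma/\log\log N}$. This holds even if all jobs have unit length, the number of machines is unlimited, and the delays take three distinct values, each at most $N$.
\end{theorem}

\begin{theorem}\label{thm:eth}
Under the Exponential Time Hypothesis (ETH), no polynomial-time algorithm approximates \SCD{} within a factor $N^{o(1)}$, with the same restrictions on the input.
\end{theorem}

We do not obtain hardness within $N^{\epsilon}$ for a fixed $\epsilon>0$; this remains open. Our third theorem shows that a reduction from \UMPS{} could not have given these bounds. It also refutes the conjecture mentioned above, unless $\NP\subseteq\mathsf{BPP}$.

\begin{theorem}\label{thm:alg}
There is a randomized polynomial-time $O(\log^9N)$-approximation algorithm for $R|\mathrm{prec}|C_{\max}$, and hence for \UMPS.
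\end{theorem}

We now outline the hardness proof. Suppose that many arcs of delay $\Delta$ lie in parallel between two jobs. A schedule loses $\Delta$ time units if it splits one of these arcs between two machines, and it loses no more if it splits all of them. Such a bundle behaves like a Boolean variable, that we call an \emph{atom}. We can arrange the atoms in any partial order, and then a schedule pays for the longest chain of atoms that it splits. Using machine loads, we can force the set of split atoms to satisfy any given monotone formula. It therefore suffices to prove hardness of finding a satisfying set with no long chain.

A weaker bound follows from a recursion like the one with which Chuzhoy, Kim and Nimavat~\cite{CKN} proved hardness of Node-Disjoint Paths. They start from a level-$1$ instance with a constant gap, and obtain the level-$(i+1)$ instance by replacing each of its demand pairs with copies of the level-$i$ instance. Their instances are flexible, so that a copy can be used wherever it is needed. The number of copies grows with the gap, which limits what a solution can gain by cheating. Substituting instances for atoms in this way doubles our gap at every level. This already rules out polylogarithmic approximations, unless $\NP$ has quasi-polynomial time algorithms.

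As in~\cite{CKN}, the obstacle to a stronger result is that each level multiplies the size by the length of the whole input formula. In the full construction we therefore give the lower-level copies a smaller task. A level-$i$ gadget stores a string of roughly $2^{2^i}$ bits and answers linear queries about it. A level-$(i+1)$ gadget cuts its string into $r$ rows and stores each row in a level-$i$ gadget. A solution whose chains have length $g$ can store $g$ candidates per row, and so $g^r$ candidates overall. We add further copies, whose number is polynomial in $g$ and in the row length, one for each of a family of hash functions. Some function of the family has no collisions among the candidates, and its copy brings their number back to $g$. Thus the gap is preserved at each level, and $O(\log\log n)$ levels suffice.

Several other ingredients have precedents. Forcing jobs onto one machine by very large delays is from~\cite{DKRSTZ}. Our intermediate problem is a variant of Minimum Monotone Satisfying Assignment, for which self-composition was used in~\cite{ABMP}, and it is close to Label Cut~\cite{ZCTZ}. Known PCPs give $\NP$-hardness of these problems within $N^{1/(\log\log N)^{O(1)}}$~\cite{DS,DHK}. Our full construction also borrows from proof composition~\cite{AS}, from the recursion of depth $\log\log n$ in~\cite{DKRS}, and from hash trees~\cite{Merkle}. PCP-free soundness against lists of constant size appears in~\cite{BK}.

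Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:sched} builds the scheduling instance. Section~\ref{sec:one} describes the level-$1$ instance and its direct amplification. Sections~\ref{sec:full}--\ref{sec:no} give the full construction and prove Theorems~\ref{thm:main} and~\ref{thm:eth}. Theorem~\ref{thm:alg} uses different techniques, and is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

All logarithms are to base $2$. In our instances of \SCD{} all jobs have length $1$. A schedule assigns to each job $j$ a machine and a start time $s(j)\ge0$, so that jobs on the same machine do not overlap. An arc is \emph{split} if its two jobs are on different machines. Every arc $(j,k)$ must satisfy $s(k)\ge s(j)+1$, and every split arc must satisfy $s(k)\ge s(j)+1+c_{jk}$. We denote the optimal makespan by $\opt$.

An \emph{ordered formula} is a pair $(Q,F)$. Here $Q$ is a finite set of \emph{atoms} with a strict partial order $\prec$, and $F$ is a formula with AND and OR gates of arbitrary positive fan-in, whose leaves are labeled by atoms. Its \emph{size} is the number of leaves. A set $S\subseteq Q$ \emph{satisfies} $F$ if $F$ is true when exactly the atoms of $S$ are true. The \emph{height} of $S$ is the largest number of elements in a chain of $S$. We always discard the atoms that do not occur in the final formula. This does not change the minimum height of a satisfying set, and it ensures that $|Q|$ is at most the size.

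We reduce from 3SAT. The input $\varphi$ has $n$ variables and $m=O(n^3)$ clauses, and we assume that $n$ is large enough. We call $\varphi$ a \textsc{Yes-Instance} if it is satisfiable, and a \textsc{No-Instance} otherwise. ETH~\cite{IP} states that, for some $\delta>0$, the two cases cannot be distinguished in time $O(2^{\delta n})$.

\section{From Ordered Formulas to Schedules}\label{sec:sched}

In this section we prove the following theorem.

\begin{theorem}\label{thm:sched}
Let $(Q,F)$ be an ordered formula of size $\sigma$, let $g\ge1$ be an integer, and let $\Delta=6\sigma^2$. In time polynomial in $\sigma$ and $g$, one can construct an instance of \SCD{} with $N$ unit jobs and delays in $\{0,\Delta,g\Delta\}$, where $g\Delta\le N=O(g\sigma^3)$, such that:
\begin{itemize}
\item if some antichain satisfies $F$, then $\opt\le3\Delta$; and
\item if every set satisfying $F$ has height at least $g$, then $\opt>g\Delta$.
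\end{itemize}
\end{theorem}

\paragraph{The Network.}
We turn $F$ into an undirected multigraph $H$ with two terminals. A leaf becomes a single edge, labeled by its atom. An OR gate becomes the series composition of the graphs of its inputs, and an AND gate becomes their parallel composition. Then $H$ is connected and has $\sigma$ edges. The terminals of a series composition are separated iff this holds for some part, and those of a parallel composition iff it holds for all parts. By induction we obtain the following.

\begin{observation}\label{obs:cut}
A set $S$ satisfies $F$ iff deleting all edges with labels in $S$ separates the terminals of $H$.
\end{observation}

Let $M=g\Delta$, and let $H^*$ be the series composition of $M$ copies of $H$, all with the same labels. We call the $M+1$ terminals of these copies \emph{junctions}. For each edge of $H^*$, we arbitrarily call one endpoint its tail and the other its head.

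\paragraph{Jobs and Arcs.}
There are two jobs $a\tin,a\tout$ for each atom $a$, two jobs $e^-,e^+$ for each edge $e$ of $H^*$, and a \emph{vertex job} for each vertex of $H^*$. The arcs are as follows.
\begin{itemize}
\item For each edge $e$, with label $a$, there is a path $a\tin\to e^-\to e^+\to a\tout$. Its middle arc has delay $\Delta$, and the other two have delay $0$.
\item For all atoms $a\prec b$, there is an arc $a\tout\to b\tin$ of delay $0$.
\item For each edge $e$, there are arcs of delay $M$ from $e^-$ to the job of its tail, and from $e^+$ to the job of its head.
\end{itemize}
This graph is acyclic, and $M\le N\le2\sigma+3M\sigma+1$.

\paragraph{Yes-Instance Analysis.}
Let $S$ be an antichain satisfying $F$, and delete from $H^*$ all edges with labels in $S$. By Observation~\ref{obs:cut}, each connected component contains at most one junction. The edges of $H^*$ that have an endpoint in a given component therefore lie in at most two copies of $H$. So there are at most $2\sigma$ such edges, and the component has at most $2\sigma+1$ vertices.

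We use one machine per component. It runs the vertex jobs of the component, the jobs $e^-$ whose tail lies in it, and the jobs $e^+$ whose head lies in it. Each job $a\tin$ or $a\tout$ has its own machine. No arc of delay $M$ is split, and an arc $e^-\to e^+$ can be split only if the label of $e$ is in $S$.

Number the atoms by $\pi:Q\to\{0,\dots,|Q|-1\}$, consistently with $\prec$, and let $\tau_a=(4\sigma+2)\pi(a)$. We give a \emph{base time} to each job other than the vertex jobs. The base time of $a\tin$ is $\tau_a$, and that of $a\tout$ is $\tau_a+4\sigma+1$. On each machine, the jobs $e^-$ with label $a$ receive distinct base times in $\tau_a+\{1,\dots,2\sigma\}$, and the jobs $e^+$ with label $a$ receive distinct base times in $\tau_a+\{2\sigma+1,\dots,4\sigma\}$. Base times are integers in $[0,\Delta)$, they are distinct on each machine, and they increase along arcs.

Call a non-vertex job \emph{late} if it is equal to, or reachable from, a job $f^+$ whose label is in $S$. A late job starts at its base time plus $\Delta$, and every other non-vertex job starts at its base time. Each machine runs its vertex jobs consecutively from time $2\Delta$. No two jobs on a machine overlap, and every arc $(j,k)$ has $s(k)\ge s(j)+1$.

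It remains to check an arc $e^-\to e^+$ with label $a\in S$. Job $e^+$ is late. Job $e^-$ is not, since a path to it from a job $f^+$ with label $b\in S$ would imply $b\prec a$. Hence $s(e^+)\ge s(e^-)+1+\Delta$. The schedule is feasible, and its makespan is at most $2\Delta+2\sigma+1\le3\Delta$.

\paragraph{No-Instance Analysis.}
Consider a schedule of makespan at most $M$. It splits no arc of delay $M$. Let $S$ be the set of labels of the edges $e$ for which the arc $e^-\to e^+$ is split. If the label of an edge is not in $S$, then the jobs of its two endpoints are on the same machine.

If $S$ did not satisfy $F$, then by Observation~\ref{obs:cut} the jobs of all $M+1$ junctions would be on one machine, which is impossible. So $S$ satisfies $F$. A chain of $t$ atoms in $S$ gives a directed path with $t$ split arcs of delay $\Delta$, so the makespan exceeds $t\Delta$. Hence $S$ has height less than $g$. This completes the proof of Theorem~\ref{thm:sched}.

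\section{The Level-1 Instance}\label{sec:one}

The atoms of the level-$1$ instance $(Q_1,F_1)$ are the literals of $\varphi$. For each variable $v$ we set $\neg v\prec v$, and there are no other relations. The formula $F_1$ is $\varphi$ itself, read as a monotone formula in its literals.

In a \textsc{Yes-Instance}, the true literals of a satisfying assignment form an antichain that satisfies $F_1$. In a \textsc{No-Instance}, every set satisfying $F_1$ contains a literal and its negation, and so it has height $2$.

\paragraph{Higher Levels and the Hardness Gap.}
Following~\cite{CKN}, we replace every atom of the level-$1$ instance with a copy of the level-$i$ instance. Let $Q_{i+1}=Q_1\times Q_i$, where $(\ell,a)\prec(\ell',a')$ iff $\ell\prec\ell'$, or $\ell=\ell'$ and $a\prec a'$. Obtain $F_{i+1}$ from $F_1$ by replacing each leaf $\ell$ with a copy of $F_i$ on the atoms $\{\ell\}\times Q_i$.

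\begin{claim}
In a \textsc{Yes-Instance}, some antichain satisfies $F_i$. In a \textsc{No-Instance}, every set satisfying $F_i$ has height at least $2^i$.
\end{claim}
\begin{proof}
We use induction on $i$. The product of satisfying antichains for $F_1$ and $F_i$ is a satisfying antichain for $F_{i+1}$. Now let $S$ satisfy $F_{i+1}$ in a \textsc{No-Instance}. The literals whose copy of $F_i$ is satisfied by $S$ form a set that satisfies $F_1$, so they include some pair $\neg v,v$. Then $S$ has a chain of $2^i$ atoms in each of these two copies, and the union of the two chains is a chain.
\end{proof}

The size of $F_i$ is at most $(3m)^i$. Fix $0<\epsilon<1$, and apply Theorem~\ref{thm:sched} with $i=\lceil\log^{1/\epsilon}n\rceil$ and $g=2^i$. Then $\log N=O(i\log n)$, and so $\log^{1-\epsilon}N=o(i)$. Hence \SCD{} has no $2^{\log^{1-\epsilon}N}$-approximation, unless $\NP$ has quasi-polynomial time algorithms. The next construction avoids the factor $3m$ per level.

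\section{The Full Construction}\label{sec:full}

\paragraph{Parameters.}
The construction depends on integers $g\ge2$, $B\ge6$ and $k\ge1$, that we choose in Section~\ref{sec:gap}. For $0\le i\le k$, let
\[
r_i=2^{2^i},\qquad n_i=Br_i,\qquad b_i=\lceil2\log(n_ig)\rceil,\qquad q_i=2^{b_i}.
\]
Then $n_0=2B$, $n_{i+1}=r_in_i$, and $n_i^2g^2\le q_i\le2n_i^2g^2$. We will ensure that
\begin{equation}\label{eq:param}
n_k\ge n\qquad\text{and}\qquad b_k\le B.
\end{equation}

\paragraph{Hash Functions.}
Let $\K_i$ be the field with $q_i$ elements, identified with $\F^{b_i}$ through a fixed basis. We write $x[t]$ for the $t$th bit of a vector $x$. For $\lambda\in\K_i$, define the $\F$-linear map
\[
h_\lambda:\F^{n_i}\to\K_i,\qquad h_\lambda(x)=\sum_{t=1}^{n_i}x[t]\,\lambda^{t-1}.
\]

\begin{observation}\label{obs:hash}
Given at most $2n_i$ subsets of $\F^{n_i}$, each of size at most $g$, there is a $\lambda\in\K_i$ such that $h_\lambda$ is injective on each of them.
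\end{observation}
\begin{proof}
Two distinct vectors collide only when $\lambda$ is a root of a fixed nonzero polynomial of degree less than $n_i$. So at most $2n_i\binom g2n_i<q_i$ values of $\lambda$ are excluded.
\end{proof}

A \emph{level-$i$ query} is a nonempty system of at most $2B$ linear equations over $\F$ in $n_i$ unknowns. For example, ``$h_\lambda(x)=u$'' is a query with $b_i$ equations. A \emph{level-$i$ gadget} $\Gamma$ consists of a partially ordered set $Q(\Gamma)$ of atoms and, for every level-$i$ query $W$, a monotone formula $T(\Gamma,W)$ over these atoms, called a \emph{test}. Informally, the test checks that the vector stored in $\Gamma$ solves $W$.

\paragraph{Level-$0$ Gadget.}
There is one atom for each vector of $\F^{n_0}$, and these atoms form a single chain, in lexicographic order. If $W$ has a solution, then $T(\Gamma,W)$ is the OR of the atoms of all its solutions. Otherwise, it is the AND of all $4^B$ atoms.

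\subsection{Level-$(i+1)$ Construction}

Fix $0\le i<k$, and write $r=r_i$ and $\K=\K_i$. We view a vector $x\in\F^{n_{i+1}}$ as a sequence $(x_1,\dots,x_r)$ of \emph{rows} $x_j\in\F^{n_i}$. A linear equation is a pair $(\alpha,\beta)\in\F^{n_{i+1}}\times\F$, and it stands for $\sum_{j=1}^r\alpha_j\cdot x_j=\beta$. For $y\in\F^{n_i}$ and $1\le j\le r$, we denote by $y\langle j\rangle\in\K$ the $j$th block of $b_i$ consecutive bits of $y$. These blocks exist, since $rb_i\le rB=n_i$.

A level-$(i+1)$ gadget $\Gamma$ consists of the following copies of the level-$i$ gadget. For each copy, we say what it is meant to store when $\Gamma$ stores $x$.
\begin{itemize}
\item \textbf{(Row Copies).} For each $1\le j\le r$ there is a copy $\Grow_j$, meant to store $x_j$.
\item \textbf{(Hash Copies).} For each $\lambda\in\K$ there is a copy $\Ghash_\lambda$, meant to store $(h_\lambda(x_1),\dots,h_\lambda(x_r))$, padded with zeros.
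\item \textbf{(Sum Copies).} For each $\alpha\in\F^{n_{i+1}}$ there is a copy $\Gsum_\alpha$, meant to store $(\alpha_1\cdot x_1,\dots,\alpha_r\cdot x_r)$, padded with zeros.
\end{itemize}
The set $Q(\Gamma)$ is the disjoint union of the atom sets of the copies, and atoms of different copies are incomparable. There are exponentially many sum copies, but the reduction only creates the atoms that occur in the final formula.

For a level-$(i+1)$ query $W$, we define
\begin{equation}\label{eq:test}
T(\Gamma,W)=\bigwedge_{\lambda,\mu\in\K}\ \bigvee_{u\in\K}\ \bigwedge_{(\alpha,\beta)\in W}\ \bigvee_{u'\in\K}\ \bigwedge_{j=1}^r\ \bigvee_{w\in\K,\ \theta\in\F}\bigl(T_1\wedge T_2\wedge T_3\bigr).
\end{equation}
Here $T_1,T_2,T_3$ are the following level-$i$ tests, in each of which $\xi\in\F^{n_i}$ is the unknown:
\begin{align*}
T_1&=T\bigl(\Ghash_\lambda,\ \{h_\mu(\xi)=u,\ \ \xi\langle j\rangle=w\}\bigr),\\
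T_2&=T\bigl(\Gsum_\alpha,\ \{h_\mu(\xi)=u',\ \ \xi[j]=\theta,\ \ \xi[1]+\dots+\xi[r]=\beta\}\bigr),\\
T_3&=T\bigl(\Grow_j,\ \{h_\lambda(\xi)=w,\ \ \alpha_j\cdot\xi=\theta\}\bigr).
\end{align*}
The three systems have $2b_i$, $b_i+2$ and $b_i+1$ equations, so they are level-$i$ queries by~\eqref{eq:param}.

\subsection{The Final Instance and the Hardness Gap}\label{sec:gap}

Let $\Gamma^*$ be a level-$k$ gadget. We interpret the first $n$ bits of a vector $\xi\in\F^{n_k}$ as an assignment to the variables of $\varphi$. For a literal $\ell$, the statement ``$\xi$ makes $\ell$ true'' is then one linear equation. Our final formula is
\begin{equation}\label{eq:final}
F^*=\bigwedge_{\lambda\in\K_k}\ \bigvee_{u\in\K_k}\ \bigwedge_{\text{clauses }C}\ \bigvee_{\ell\in C}\ T\bigl(\Gamma^*,\ \{h_\lambda(\xi)=u,\ \ \xi\text{ makes }\ell\text{ true}\}\bigr).
\end{equation}

Let $s_i$ be the largest size of a level-$i$ test. Then $s_0\le4^B$. Multiplying the fan-ins in~\eqref{eq:test}, and using $n_i\ge12$, we get
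\[
s_{i+1}\le q_i^2\cdot q_i\cdot2B\cdot q_i\cdot r_i\cdot2q_i\cdot3s_i=12n_iq_i^5s_i\le q_i^6s_i.
\]
Hence the size $\sigma$ of $F^*$ satisfies
\begin{equation}\label{eq:size}
\sigma\le3m\cdot4^B\prod_{i=0}^kq_i^6.
\end{equation}
An atom is named by the indices of the $k$ nested copies that contain it, together with a vector of $\F^{n_0}$. Two atoms are comparable iff their indices agree. So $F^*$, and the order on the atoms occurring in it, can be computed in time polynomial in the bound~\eqref{eq:size}.

In the next two sections we show that an antichain satisfies $F^*$ in a \textsc{Yes-Instance}, and that no set of height at most $g$ does so in a \textsc{No-Instance}. By Theorem~\ref{thm:sched}, a $(g/3)$-approximate solution to an instance of \SCD{} with $g\le N=O(g\sigma^3)$ jobs then decides whether $\varphi$ is satisfiable. Given these two facts, it only remains to choose the parameters.

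\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lceil\log\log n\rceil$, $B=\lceil5\log n\rceil$ and $g=\lfloor n^{1/\log\log n}\rfloor$. Then $n\le r_k\le n^2$ and $b_k\le(4+o(1))\log n$, so~\eqref{eq:param} holds. Since $\prod_{i=0}^kr_i\le r_k^2\le n^4$, we have
\[
\prod_{i=0}^kq_i\le(2B^2g^2)^{k+1}n^8=n^{O(1)}.
\]
The reduction therefore takes polynomial time, and $N\le n^{c}$ for a constant $c\ge1$. For $\gamma=1/(2c)$ and large $n$, we get $N^{\gamma/\log\log N}\le n^{1/(2\log\log n)}\le g/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
Let $k$ be a constant, $B=\lceil n/r_k\rceil$ and $g=2^{\lfloor B/3\rfloor}$. Then $b_k\le2B/3+O(\log n)$, so~\eqref{eq:param} holds for large $n$. Every $q_i$ is at most $2^B$, so $N\le2^{O(kB)}=g^{O(k)}$. Any factor $N^{o(1)}$ is thus at most $g/3$ for large $n$. A polynomial-time algorithm with this factor would decide 3SAT in time $2^{O(kn/r_k)}$, where the constant in the exponent does not depend on $k$. For large enough $k$, this contradicts ETH.
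\end{proof}

\section{Yes-Instance Analysis}\label{sec:yes}

This section proves the following theorem.

\begin{theorem}\label{thm:yes}
If $\varphi$ is a \textsc{Yes-Instance}, then some antichain satisfies $F^*$.
\end{theorem}

We first show that a gadget can store any vector.

\begin{lemma}\label{lem:store}
For every level-$i$ gadget $\Gamma$ and every $x\in\F^{n_i}$, there is an antichain $S(\Gamma,x)\subseteq Q(\Gamma)$ that satisfies $T(\Gamma,W)$ for all queries $W$ that $x$ solves.
\end{lemma}
\begin{proof}
At level $0$, we take the single atom of $x$. At level $i+1$, we apply the induction hypothesis to each copy, with the vector that it is meant to store, and take the union of the resulting sets. This is an antichain, as atoms of different copies are incomparable.

Suppose that $x$ solves $W$. Let $y^\lambda$ and $z^\alpha$ be the vectors stored in $\Ghash_\lambda$ and $\Gsum_\alpha$. At the OR gates of~\eqref{eq:test}, choose
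\[
u=h_\mu(y^\lambda),\qquad u'=h_\mu(z^\alpha),\qquad w=h_\lambda(x_j),\qquad\theta=\alpha_j\cdot x_j.
\]
Each choice depends only on indices that precede it in~\eqref{eq:test}. The vectors $y^\lambda$, $z^\alpha$ and $x_j$ solve the queries of $T_1$, $T_2$ and $T_3$, respectively. By the induction hypothesis, all three tests are satisfied.
\end{proof}

To prove Theorem~\ref{thm:yes}, let $x\in\F^{n_k}$ be a satisfying assignment of $\varphi$, padded with zeros. In~\eqref{eq:final}, choose $u=h_\lambda(x)$, and choose a true literal in each clause. By Lemma~\ref{lem:store}, the antichain $S(\Gamma^*,x)$ satisfies $F^*$.

\section{No-Instance Analysis}\label{sec:no}

This section proves the following theorem.

\begin{theorem}\label{thm:no}
If $\varphi$ is a \textsc{No-Instance}, then no set of height at most $g$ satisfies $F^*$.
\end{theorem}

The main step is to show that such a set stores at most $g$ vectors in a gadget of any level. It is important that the list below does not depend on the query.

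\begin{lemma}\label{lem:list}
Let $\Gamma$ be a level-$i$ gadget, and let $S\subseteq Q(\Gamma)$ have height at most $g$. There is a list $\LL(\Gamma)\subseteq\F^{n_i}$ of at most $g$ vectors such that, for every query $W$, if $S$ satisfies $T(\Gamma,W)$, then some vector of $\LL(\Gamma)$ solves $W$.
\end{lemma}

\begin{proof}
At level $0$, let $\LL(\Gamma)$ consist of the vectors whose atoms lie in $S$. The atoms form a chain, so there are at most $g$ such vectors. If $W$ has a solution, the assertion is immediate. Otherwise $S$ does not satisfy the test, since $4^B\ge q_k>g$.

Now let $\Gamma$ have level $i+1$. The induction hypothesis, applied to the part of $S$ in each copy, gives a list for every copy.

\emph{Defining the list.} By Observation~\ref{obs:hash}, there is a $\lambda\in\K$ such that $h_\lambda$ is injective on each of the lists $\LL(\Grow_1),\dots,\LL(\Grow_r)$. Fix this $\lambda$. Let $\LL(\Gamma)$ consist of all vectors $(x_1,\dots,x_r)$ for which there is a $y\in\LL(\Ghash_\lambda)$ with
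\[
x_j\in\LL(\Grow_j)\quad\text{and}\quad h_\lambda(x_j)=y\langle j\rangle\qquad\text{for all }1\le j\le r.
\]
By injectivity, each $y$ accounts for at most one such vector. Hence $|\LL(\Gamma)|\le g$.

\emph{Finding a solution.} Suppose that $S$ satisfies $T(\Gamma,W)$. Consider the list $\LL(\Ghash_\lambda)$ and the lists $\LL(\Gsum_\alpha)$ for $(\alpha,\beta)\in W$. These are at most $2B+1\le2n_i$ lists, so there is a $\mu\in\K$ such that $h_\mu$ is injective on each of them.

We follow the branch $(\lambda,\mu)$ of~\eqref{eq:test}, and choose a satisfied input at each OR gate. This gives one value $u$, a value $u'$ for each equation of $W$, and values $w,\theta$ for each equation and each $j$, such that $T_1,T_2,T_3$ are satisfied. We apply the induction hypothesis to these three tests in turn.
\begin{itemize}
\item Test $T_1$ gives a vector $y\in\LL(\Ghash_\lambda)$ with $h_\mu(y)=u$ and $y\langle j\rangle=w$. Since $u$ is fixed and $h_\mu$ is injective on this list, $y$ depends neither on the equation nor on $j$.
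\item Test $T_3$ gives a vector $x_j\in\LL(\Grow_j)$ with $h_\lambda(x_j)=w=y\langle j\rangle$ and $\alpha_j\cdot x_j=\theta$. Since $h_\lambda$ is injective on this list, $x_j$ does not depend on the equation.
\item Test $T_2$ gives a vector $z\in\LL(\Gsum_\alpha)$ with $h_\mu(z)=u'$, $z[j]=\theta$ and $z[1]+\dots+z[r]=\beta$. For a fixed equation $u'$ is fixed, so $z$ does not depend on $j$.
\end{itemize}
As $W$ is nonempty, the first two items define a single vector $x=(x_1,\dots,x_r)$, and $x\in\LL(\Gamma)$. For each equation $(\alpha,\beta)\in W$, the last two items give
\[
\sum_{j=1}^r\alpha_j\cdot x_j=\sum_{j=1}^rz[j]=\beta.
\]
So $x$ solves $W$.
\end{proof}

To prove Theorem~\ref{thm:no}, suppose that a set of height at most $g$ satisfies $F^*$. Choose $\lambda\in\K_k$ such that $h_\lambda$ is injective on $\LL(\Gamma^*)$. By~\eqref{eq:final} and Lemma~\ref{lem:list}, there is a value $u$ such that every clause is satisfied by some $x\in\LL(\Gamma^*)$ with $h_\lambda(x)=u$. There is only one such vector, so it satisfies all clauses of $\varphi$, a contradiction.

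\appendix
\section*{Appendix}
\section{Approximating $R|\mathrm{prec}|C_{\max}$: Proof of Theorem~\ref{thm:alg}}

Let $J$ be the set of $N$ jobs, and write $j\to k$ if $j$ must complete before $k$ starts. We compute fractional completion times together with a metric on $J$, such that along each arc the completion time grows by at least the distance. Adding a Lipschitz function to suitably scaled completion times then preserves the precedence constraints, and a random such function spreads out the load.

The random function and its analysis follow the work of Feige~\cite{Feige} and Rao~\cite{Rao} on bandwidth. We also use the sparse covers of Awerbuch and Peleg~\cite{AP}, filtering as in Lin and Vitter~\cite{LV}, and a final step due to Shmoys, Stein and Wein~\cite{SSW}. Metrics on jobs were used for a different purpose in~\cite{DKRTZ}. We do not try to optimize the exponent.

\paragraph{Preprocessing.}
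The optimum lies between $P/N$ and $P$, where $P=\sum_j\min_ip_{ij}$. By trying $O(\log N)$ scalings, we may assume that $N/2\le\opt\le N$. Round every finite $p_{ij}$ up to the nearest value in $\{1,2,4,\dots\}$. A length $p$ becomes at most $2p+1$, so the new optimum is at most $3N$. Let $T$ be the smallest power of two with $T\ge3N$, let $\RR=\{1,2,4,\dots,T\}$, and let $\ell=\lceil4\log N\rceil+4$. Then $|\RR|\le\ell$. It suffices to find a schedule of makespan $O(\ell^9T)$.

\paragraph{The Linear Program.}
The variables are $x_{ij}\ge0$ for the pairs with $p_{ij}\le T$, times $C_j$, a pseudometric $d$ on $J$ with values at most $T$, and $y^{u,r}_{ij}\in[0,x_{ij}]$ for $u\in J$ and $r\in\RR$. Write $\bar p_j=\sum_ip_{ij}x_{ij}$ and $R(r)=4\ell^3r$. The constraints are:
\begin{align}
&\textstyle\sum_ix_{ij}=1,\qquad \bar p_j\le C_j\le T&&\text{for all }j;\notag\\
&C_k-C_j\ge d(j,k),\qquad C_k-C_j\ge\bar p_k&&\text{for all }j\to k;\label{lp:prec}\\
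&\textstyle\sum_i\bigl(x_{ij}-y_{ij}^{u,r}\bigr)\le d(u,j)/R(r)&&\text{for all }u,r,j;\label{lp:near}\\
&\textstyle\sum_{j:\,p_{ij}\le r}p_{ij}\,y_{ij}^{u,r}\le3R(r)&&\text{for all }u,r,i.\label{lp:load}
\end{align}
An optimal schedule gives a feasible solution. Take its assignment $x$ and its completion times, and let $d(j,k)=|C_j-C_k|$. Let $y^{u,r}_{ij}=x_{ij}$ if $d(u,j)\le R(r)$, and $y^{u,r}_{ij}=0$ otherwise. The jobs counted in~\eqref{lp:load} then all run on machine $i$ within an interval of length $3R(r)$. We now fix any feasible solution, and let $\Ball(u,r)=\{j\mid d(u,j)\le r\}$.

\begin{claim}[\cite{AP}]
For each $r\in\RR$, one can efficiently find a family of subsets of $J$, called clusters of scale $r$, such that every set $\Ball(j,r)$ is contained in a cluster, every cluster has diameter at most $\ell r$, and every job lies in at most $\ell$ clusters.
\end{claim}
\begin{proof}
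We work in phases. A phase starts with the set $V$ of jobs that have not yet been served. While $V\neq\emptyset$, pick $v\in V$ and the smallest integer $a\ge0$ with $|V\cap\Ball(v,2r(a+1))|\le2|V\cap\Ball(v,2ra)|$. Then $a\le\log N$. Serve the jobs of $V\cap\Ball(v,2ra)$ by making the union of their balls of radius $r$ a cluster, and remove $\Ball(v,2r(a+1))$ from $V$. The clusters of one phase are disjoint, and each has diameter at most $(4\log N+2)r$. A phase serves at least half of the remaining jobs, so there are at most $\log N+1$ phases.
\end{proof}

For a cluster $K$, let $r_K$ be its scale, and fix a job $u_K\in K$. Over all scales, each job lies in at most $\ell^2$ clusters.

\paragraph{Choosing the Machines.}
Let $x'_{ij}=\min_{K\ni j}y_{ij}^{u_K,r_K}$ if $p_{ij}\le4\bar p_j$, and let $x'_{ij}=0$ otherwise. Compared with $\sum_ix_{ij}=1$, each cluster containing $j$ causes a loss of at most $1/(4\ell^2)$, by~\eqref{lp:near}. The bound on $p_{ij}$ causes a loss of at most $1/4$, by Markov's inequality. So $\sum_ix'_{ij}\ge1/2$.

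Independently for each $j$, assign $j$ to machine $i$ with probability $\pi_{ij}=x'_{ij}/\sum_{i'}x'_{i'j}\le2x'_{ij}$. Let $p_j\le4\bar p_j$ be its resulting length. Applying~\eqref{lp:load} to a cluster of scale $r$ containing $\Ball(u,r)$, we get
\begin{equation}\label{eq:density}
\sum_{j\in\Ball(u,r):\ p_{ij}=p}\pi_{ij}\le\frac{24\ell^3r}{p}\qquad\text{for all }i,u\text{ and all }p,r\in\RR\text{ with }p\le r.
\end{equation}

\paragraph{Choosing the Slots.}
For each cluster $K$, independently choose a uniform $\eta_K\in[0,1]$. With the convention $d(j,\emptyset)=\infty$, define
\[
f(j)=\sum_K\eta_K\cdot\min\{r_K,\ d(j,J\setminus K)\},\qquad t_j=(2\ell^2+8)C_j+f(j).
\]
Each summand of $f$ is $1$-Lipschitz and vanishes outside $K$. So $|f(j)-f(k)|\le2\ell^2d(j,k)$, and $0\le f(j)\le2\ell T$. It follows that $2p_j\le t_j=O(\ell^2T)$. By~\eqref{lp:prec}, we also have $t_k-t_j\ge8\bar p_k\ge2p_k$ whenever $j\to k$.

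A \emph{slot} is an interval $[ap,(a+1)p)$ with $p\in\RR$ and an integer $a\ge0$. Let $I_j$ be the last slot of length $p_j$ that ends by time $t_j$. It begins after time $t_j-2p_j$. Therefore, if $j\to k$, then $I_j$ ends before $I_k$ begins. Let $Z_{i,I}$ be the number of jobs with machine $i$ and slot $I$.

\begin{claim}\label{claim:load}
With probability at least $1/2$, we have $Z_{i,I}\le200\ell^6$ for all $i$ and $I$.
\end{claim}
\begin{proof}
Fix a machine $i$ and a slot $I=[ap,(a+1)p)$, and consider only the jobs with $p_{ij}=p$. Let $E_j$ be the event that $t_j\in[(a+1)p,(a+2)p)$. Job $j$ is counted in $Z_{i,I}$ iff it is assigned to $i$ and $E_j$ holds. The events $E_j$ are independent of the assignment.

Let $\psi(\delta)=\min\{1,2\ell p/\delta\}$, with $\psi(0)=1$. For distinct jobs $j_1,\dots,j_s$, where $s\ge2$, let $\delta=d(j_s,\{j_1,\dots,j_{s-1}\})$. We claim that
\begin{equation}\label{eq:fresh}
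\Pr[E_{j_1}\wedge\dots\wedge E_{j_s}]\le\psi(\delta)\cdot\Pr[E_{j_1}\wedge\dots\wedge E_{j_{s-1}}].
\end{equation}
This is trivial if $\delta\le\ell$. Otherwise, take the largest $r\in\RR$ with $\ell r<\delta$. Since $\delta\le T$, we have $r\ge\delta/(2\ell)$. A cluster $K$ of scale $r$ that contains $\Ball(j_s,r)$ contains none of $j_1,\dots,j_{s-1}$. So $\eta_K$ has coefficient $r$ in $f(j_s)$, and it does not affect the earlier events. Conditioned on all the other variables, $E_{j_s}$ has probability at most $p/r$. This proves~\eqref{eq:fresh}.

Next, fix a job $u$. Group the jobs $j$ according to whether $d(u,j)\le p$, or $r/2<d(u,j)\le r$ for some $r\in\RR$ with $r>p$. There are at most $\ell$ groups. By~\eqref{eq:density}, each contributes at most $96\ell^4$ to $\sum_j\pi_{ij}\psi(d(u,j))$. Summing over $u\in\{j_1,\dots,j_{s-1}\}$, we obtain
\[
\sum_j\pi_{ij}\,\psi\bigl(d(j,\{j_1,\dots,j_{s-1}\})\bigr)\le96\ell^6\qquad\text{for }2\le s\le\ell.
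\]

Let $Y_{i,I}=Z_{i,I}(Z_{i,I}-1)\cdots(Z_{i,I}-\ell+1)$ be the number of sequences of $\ell$ distinct jobs with machine $i$ and slot $I$. Using~\eqref{eq:fresh}, and summing over $j_\ell,\dots,j_2$ in turn, we get $\mathbb E[Y_{i,I}]\le(96\ell^6)^{\ell-1}\,\mathbb E[Z_{i,I}]$. As $\sum_{i,I}Z_{i,I}=N$, the expectation of $\sum_{i,I}Y_{i,I}$ is at most $N(96\ell^6)^\ell$. If some $Z_{i,I}$ exceeds $200\ell^6$, then this sum is at least $(192\ell^6)^\ell$. By Markov's inequality, this happens with probability at most $N2^{-\ell}\le1/2$.
\end{proof}

\paragraph{The Schedule.}
We repeat the random choices until the bound of Claim~\ref{claim:load} holds. We then process the slots one at a time, in the order of their left endpoints, breaking ties arbitrarily. For a slot $I$, each machine runs its jobs with slot $I$ consecutively, which takes time at most $200\ell^6|I|$. If $j\to k$, then $I_j$ is processed before $I_k$, so the schedule is feasible. For each of the at most $\ell$ slot lengths, the slots in use have total length $O(\ell^2T)$. The makespan is therefore $O(\ell^9T)$, which proves Theorem~\ref{thm:alg}.

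\begin{thebibliography}{99}\small
\bibitem{ABMP} M.~Alekhnovich, S.~Buss, S.~Moran, T.~Pitassi. Minimum propositional proof length is NP-hard to linearly approximate. \emph{J. Symbolic Logic}, 2001.
\bibitem{AS} S.~Arora, S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM}, 1998.
\bibitem{AP} B.~Awerbuch, D.~Peleg. Sparse partitions. \emph{FOCS}, 1990.
\bibitem{Bansal} N.~Bansal. Scheduling open problems: old and new. Talk at \emph{MAPSP}, 2017.
\bibitem{BK} L.~Barto, M.~Kozik. Combinatorial gap theorem and reductions between promise CSPs. \emph{SODA}, 2022.
\bibitem{CKN} J.~Chuzhoy, D.~H.~K.~Kim, R.~Nimavat. New hardness results for routing on disjoint paths. \emph{STOC}, 2017. arXiv:1611.05429.
\bibitem{DKRSTZ} S.~Davies, J.~Kulkarni, T.~Rothvoss, S.~Sandeep, J.~Tarnawski, Y.~Zhang. On the hardness of scheduling with non-uniform communication delays. \emph{SODA}, 2022.
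\bibitem{DKRTZ} S.~Davies, J.~Kulkarni, T.~Rothvoss, J.~Tarnawski, Y.~Zhang. Scheduling with communication delays via LP hierarchies and clustering. \emph{FOCS}, 2020.
\bibitem{DHK} I.~Dinur, P.~Harsha, G.~Kindler. Polynomially low error PCPs with polyloglog $n$ queries via modular composition. \emph{STOC}, 2015.
\bibitem{DKRS} I.~Dinur, G.~Kindler, R.~Raz, S.~Safra. Approximating CVP to within almost-polynomial factors is NP-hard. \emph{Combinatorica}, 2003.
\bibitem{DS} I.~Dinur, S.~Safra. On the hardness of approximating label-cover. \emph{Inform. Process. Lett.}, 2004.
\bibitem{Feige} U.~Feige. Approximating the bandwidth via volume respecting embeddings. \emph{J. Comput. System Sci.}, 2000.
\bibitem{GRT} V.~Guruswami, X.~Ren, S.~Tang. Inapproximability of unique-machine precedence scheduling for unit-length jobs. Preprint, 2026. (Cited from memory; not used in any proof.)
\bibitem{HLV} J.~A.~Hoogeveen, J.~K.~Lenstra, B.~Veltman. Three, four, five, six, or the complexity of scheduling with communication delays. \emph{Oper. Res. Lett.}, 1994.
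\bibitem{IP} R.~Impagliazzo, R.~Paturi. On the complexity of $k$-SAT. \emph{J. Comput. System Sci.}, 2001.
\bibitem{KMPS} V.~S.~A.~Kumar, M.~V.~Marathe, S.~Parthasarathy, A.~Srinivasan. Scheduling on unrelated machines under tree-like precedence constraints. \emph{Algorithmica}, 2009.
\bibitem{LV} J.-H.~Lin, J.~S.~Vitter. $\epsilon$-approximations with minimum packing constraint violation. \emph{STOC}, 1992.
\bibitem{MRSSV} B.~Maiti, R.~Rajaraman, D.~Stalfa, Z.~Svitkina, A.~Vijayaraghavan. Scheduling precedence-constrained jobs on related machines with communication delay. \emph{FOCS}, 2020.
\bibitem{MS} M.~Mastrolilli, O.~Svensson. Hardness of approximating flow and job shop scheduling problems. \emph{J. ACM}, 2011.
\bibitem{Merkle} R.~Merkle. A digital signature based on a conventional encryption function. \emph{CRYPTO}, 1987.
\bibitem{PY} C.~H.~Papadimitriou, M.~Yannakakis. Towards an architecture-independent analysis of parallel algorithms. \emph{SIAM J. Comput.}, 1990.
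\bibitem{RSY} R.~Rajaraman, D.~Stalfa, S.~Yang. Scheduling under non-uniform job and machine delays. \emph{ICALP}, 2023.
\bibitem{Rao} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. \emph{SoCG}, 1999.
\bibitem{RS} V.~J.~Rayward-Smith. UET scheduling with unit interprocessor communication delays. \emph{Discrete Appl. Math.}, 1987.
\bibitem{SW} P.~Schuurman, G.~J.~Woeginger. Polynomial time approximation algorithms for machine scheduling: ten open problems. \emph{J. Scheduling}, 1999.
\bibitem{SSW} D.~B.~Shmoys, C.~Stein, J.~Wein. Improved approximation algorithms for shop scheduling problems. \emph{SIAM J. Comput.}, 1994.
\bibitem{ZCTZ} P.~Zhang, J.-Y.~Cai, L.~Tang, W.~Zhao. Approximation and hardness results for label cut and related problems. \emph{J. Comb. Optim.}, 2011.
\end{thebibliography}
\end{document}
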